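\documentclass[12pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\renewcommand{\mod}{\operatorname{mod}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\Add}{\operatorname{Add}}
\newcommand{\Fac}{\operatorname{Fac}}
\newcommand{\Sub}{\operatorname{Sub}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\soc}{\operatorname{soc}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\repdim}{\operatorname{rep.dim.}}
\newcommand{\gldim}{\operatorname{gl.dim.}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\cC}{\mathcal{C}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
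\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{example}[theorem]{Example}

\title{The representation dimension of tame Artin algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every generically tame Artin algebra has representation dimension
at most three, and that the same holds for every Artin algebra which is not
generically wild. No ground field is needed. We also show that, over an
algebraically closed field, the module varieties of an algebra of representation
dimension at most three have polynomially many irreducible components, all of
them stably rational.
\end{abstract}

\section{Introduction}
\label{sec:intro}

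Auslander defined the representation dimension of an Artin algebra in \cite{Au},
where he showed that it is at most two exactly for the representation-finite
algebras. It is always finite \cite{I}, and it can be arbitrarily large
\cite{Ro}. The value three is of particular importance, because Igusa and
Todorov proved that it forces the finitistic dimension to be finite \cite{IT}.
In view of the recently announced algebra of infinite finitistic dimension
\cite{OA}, this conclusion cannot be taken for granted.

Auslander hoped that his invariant would reflect the distance of an algebra from
finite representation type. This led to the conjecture that an Artin algebra of
tame type has representation dimension at most three, see
\cite[Conjecture~1]{Y} and the introduction of \cite{AST2}. It was verified for
special biserial algebras \cite{EHIS} and for selfinjective algebras of
Euclidean type \cite{AST1}. In \cite{AST3}, Assem, Skowro\'nski and Trepode
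extended the latter result to socle equivalent algebras over an arbitrary field.
Very recently, Chen, Chen, Wen and Xia proved the conjecture for all finite
dimensional algebras over an algebraically closed field \cite{CCWX}.

The purpose of this paper is to prove the conjecture for all Artin algebras.
The general case does not reduce to the algebraically closed one. An Artin
algebra need not contain a field, and over an imperfect field a tame algebra may
become wild when scalars are extended (Example~\ref{ex:5.1}). Moreover, the
theorems of Drozd and Crawley-Boevey on tame algebras \cite{Dr,CB1} are not
available in this generality.

For Artin algebras, tameness is defined by means of generic modules
\cite{CB2,CB3}. An algebra is \emph{generically tame} if it has only finitely
many generic modules of each endolength. It is \emph{generically wild} if it has
a generic module whose endomorphism ring satisfies no polynomial identity. Over
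an algebraically closed field these notions agree with the usual ones
\cite{CB2}; for perfect fields see \cite{BPS}. As far as we know, it is open
whether they are complementary in general, and we do not settle this question.
Our main theorem therefore covers both possible meanings of the word tame.

\begin{maintheorem}
\label{th:A}
Let $A$ be an Artin algebra which is generically tame, or which is not
generically wild. Then the representation dimension of $A$ is at most three.
\end{maintheorem}

The overall plan of the proof is that of \cite{CCWX}. One bounds the last
radical layer of the indecomposable modules generated by $\rad A$, deduces that
there are only finitely many such modules, and then builds approximations. In
\cite{CCWX} the bound comes from a comparison of extension groups over an
algebraically closed field. We obtain it in a different way. A module with a
large last layer determines a wild hereditary algebra $H$ and a functor $\Phi$
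from a category of $A$-modules to $H$-modules, and suitable generic $H$-modules
can be lifted along $\Phi$. This uses neither reduction algorithms nor any
separability hypothesis. The only fact needed about wildness is the classical
one for hereditary algebras.

We then ask what representation dimension three means geometrically. Our second
result holds for tame and wild algebras alike.

\begin{maintheorem}
\label{th:B}
Let $A$ be a finite dimensional algebra of representation dimension at most
three over an algebraically closed field. Then every irreducible component of
the variety of $d$-dimensional $A$-modules is stably rational, and the number of
these components is bounded by a polynomial in $d$.
\end{maintheorem}

The closest earlier result known to us is Richmond's stratification of module
varieties by the isomorphism class of the syzygy \cite{Ri}, which is finite for
torsionless-finite algebras. The proof of Theorem~\ref{th:B} is a relative
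version of that idea. The two theorems have the following consequences.

\begin{maincorollary}
\label{cor:C}
Let $A$ be a generically tame Artin algebra. Then $A$ has finite finitistic
dimension. If $A$ is selfinjective, then its stable module category has
dimension at most one. If $A$ is finite dimensional over an algebraically closed
field, then the number of irreducible components of its module varieties grows
at most polynomially.
\end{maincorollary}

The second assertion is \cite[Conjecture~2]{Y}, with tameness understood as
generic tameness.

The paper is arranged as follows. Section~\ref{sec:preliminary} collects what we
need on the representation dimension and on generic modules.
Theorem~\ref{th:A} is proved in Section~\ref{sec:radical}, while
Theorem~\ref{th:B} and Corollary~\ref{cor:C} are proved in
Section~\ref{sec:varieties}. We close with three examples in
Section~\ref{sec:examples}.

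\section{Representation dimension and generic modules}
\label{sec:preliminary}

\subsection{Notation.}
Let $A$ be an Artin algebra over a commutative artinian ring $k$, and let $J$ be
its radical. Modules are right modules. We write $\Mod A$ for the category of
all modules, $\mod A$ for that of the finitely generated ones, and $(-)^*$ for
the usual duality. The length of a $k$-module $X$ is denoted by $\ell(X)$.

For $N\in\mod A$, the categories $\add N$, $\Fac N$ and $\Sub N$ consist of the
direct summands, the quotients and the submodules of finite direct sums of
copies of $N$, respectively. The category $\Add N$ consists of the direct
summands of arbitrary direct sums of copies of $N$. A subcategory is \emph{of
finite type} if it contains only finitely many indecomposable modules up to
isomorphism. Our general reference is \cite{ARS}.

All the properties considered below are Morita invariant and can be checked on
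each block. We therefore assume, until the end of Section~\ref{sec:radical},
that $A$ is basic and that $k$ is local, with maximal ideal $\mathfrak m$ and
residue field $\kappa$. Then $A/J$ is a product of finite dimensional division
algebras over $\kappa$. We denote by $c$ the largest of their dimensions.

\subsection{Representation dimension.}
The \emph{representation dimension} $\repdim A$ is the least value of
$\gldim\End_A M$, taken over all generator-cogenerators $M$ of $\mod A$. A
morphism $M_0\to X$ with $M_0\in\add M$ is a \emph{right $\add M$-approximation}
if $\Hom_A(M,M_0)\to\Hom_A(M,X)$ is surjective. The following criterion goes
back to Auslander, see \cite{EHIS} or \cite[(4.3)]{R3}.

\begin{theorem}
\label{th:2.1}
Let $M$ be a generator-cogenerator of $\mod A$. Then $\gldim\End_A M\leqslant3$
if and only if every $X\in\mod A$ has a right $\add M$-approximation whose
kernel lies in $\add M$. In this case, the kernel of every right
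$\add M$-approximation lies in $\add M$.
\end{theorem}

We also need a standard variant of the first Brauer--Thrall theorem.

\begin{lemma}
\label{lem:2.2}
Let $N\in\mod A$. If the indecomposable modules in $\Fac N$ have bounded length,
then $\Fac N$ is of finite type.
\end{lemma}

\begin{proof}
Let $b$ be a bound for their composition lengths. Write $tX$ for the largest
submodule of $X$ lying in $\Fac N$. For an indecomposable $Z\in\Fac N$, choose a
right almost split morphism $B_Z\to Z$ in $\mod A$. Every morphism from $\Fac N$
to $Z$ which is not a retraction factors through $tB_Z$. The restrictions of
$tB_Z\to Z$ to indecomposable summands are not isomorphisms.

Let $\mathcal X_0$ be the set of indecomposable summands of $t(A^*)$, and let
$\mathcal X_{i+1}$ be the set of indecomposable summands of the $tB_Z$ with
$Z\in\mathcal X_i$. Each $\mathcal X_i$ is finite up to isomorphism. Suppose
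that an indecomposable $Z'\in\Fac N$ lies in no $\mathcal X_i$ with $i<2^b$.
Then every morphism $Z'\to t(A^*)$ is a sum of morphisms, each of which factors
through a chain of $2^b$ non-isomorphisms between indecomposable modules of
$\Fac N$. It is therefore zero, by the Harada--Sai lemma. But $Z'$ has a nonzero
morphism to $A^*$, and its image lies in $t(A^*)$, a contradiction.
\end{proof}

\subsection{Generic modules.}
The \emph{endolength} of $X\in\Mod A$ is its length as a module over $\End_A X$.
We call $X$ \emph{endofinite} if this length is finite.

\begin{definition*}
A module is \emph{generic} if it is indecomposable, endofinite and of infinite
length. The algebra $A$ is \emph{generically tame} if, for each $d$, there are
only finitely many isomorphism classes of generic modules of endolength $d$. It
is \emph{generically wild} if there is a generic module whose endomorphism ring
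is not a PI ring.
\end{definition*}

For part (a) of the next statement we refer to \cite[Section~4]{CB3}. Part (b)
is the restriction to endofinite modules of Herzog's duality \cite{He}, see also
\cite{P}.

\begin{theorem}
\label{th:2.3}
\begin{enumerate}
\item[(a)] A module of endolength $d<\infty$ is a direct sum of indecomposable
modules of endolength at most $d$. Their endomorphism rings are local, with
nilpotent radical.
\item[(b)] There is a bijection between the isomorphism classes of generic
$A$-modules and of generic $A^{\op}$-modules. It preserves the endolength, and
replaces the residue division ring of the endomorphism ring by its opposite.
\end{enumerate}
\end{theorem}

Thus generic tameness and generic wildness are left-right symmetric. Also, a
generic module over a quotient algebra of $A$ is a generic $A$-module. The
following theorem is \cite[8.2 and 8.4]{CB3}; it goes back to Ringel \cite{R1}.

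\begin{theorem}
\label{th:2.4}
Let $H$ be a finite dimensional hereditary $\kappa$-algebra whose quadratic form
is indefinite. Then there exist a finite field extension $F$ of $\kappa$ and an
$F\langle x,y\rangle$-$H$-bimodule $T$, finitely generated and projective over
$F\langle x,y\rangle$, such that the $\kappa$-linear functor
\[
 -\otimes_{F\langle x,y\rangle}T:\Mod F\langle x,y\rangle\to\Mod H
\]
is fully faithful.
\end{theorem}

\subsection{A ring of coefficients.}
For a ring $R$, let $\sigma$ be the automorphism of the Laurent series ring
$R((u))$ given by the substitution $u\mapsto u+u^2$. Let
\[
 R^\sharp=R((u))((v;\sigma))
\]
be the ring of skew Laurent series in $v$, where $va=\sigma(a)v$ for
$a\in R((u))$. If $R$ is a division ring, then so is $R^\sharp$. We set
$\Omega=k^\sharp$ and $\Delta=\kappa^\sharp$. The subring $k$ is central in
$\Omega$, and all bimodules below are $k$-central.

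\begin{lemma}
\label{lem:2.5}
\begin{enumerate}
\item[(a)] $\Omega$ is a free $k$-module, and $\Omega/\mathfrak m\Omega=\Delta$.
\item[(b)] For every finite dimensional division algebra $D$ over $\kappa$, the
ring $\Delta\otimes_\kappa D$ is a division ring.
\item[(c)] $\Omega\otimes_kA^{\op}$ is an artinian ring with radical
$\Omega\otimes_kJ$.
\item[(d)] If $F$ is a field, then the division subring of $F^\sharp$ generated
by $F$, $u$ and $v$ is not a PI ring.
\end{enumerate}
\end{lemma}

\begin{proof}
For a finitely generated $k$-module $N$, we have $\Omega\otimes_kN=N((u))((v))$.
This is exact in $N$. Hence $\Omega$ is flat over the local artinian ring $k$,
and so it is free. The same formula gives $\Omega/\mathfrak m\Omega=\Delta$ and
$\Delta\otimes_\kappa D=D^\sharp$, which proves (a) and (b).

The ring in (c) has finite length over $\Omega$. Its ideal $\Omega\otimes_kJ$ is
nilpotent, and the quotient is a product of division rings by (b). This proves
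(c).

For $i>0$, the series $\sigma^i(u)$ is a polynomial of degree $2^i$. Hence
$\sigma^i(u)\neq u$ for all $i\ne0$, and the centraliser of $u$ in $F^\sharp$ is
$F((u))$. The centre of the division ring in (d) therefore lies in $F((u))$, and
the powers of $v$ are linearly independent over it. By Kaplansky's theorem, a
division ring of infinite dimension over its centre is not a PI ring.
\end{proof}

\section{Quotients of the radical}
\label{sec:radical}

Up to and including Proposition~\ref{prop:3.4}, we fix a two-sided ideal
$I\subseteq J$ with $JI=0$, and an indecomposable module $Z\in\Fac J$. Note that
$ZI=0$ and $I^2=0$. We put
\[
 E=\End_AZ,\qquad D=E/\rad E,\qquad W=\Hom_A(I,Z).
\]
Then $W$ is an $E$-$A$-bimodule, with $(ewa)(b)=e(w(ab))$ for $b\in I$, and
$WJ=0$. The same formula makes $\Hom_A(J,Z)$ a bimodule. The object of interest
is the subbimodule
\[
 W_0=\Im\bigl(\Hom_A(J,Z)\to\Hom_A(I,Z)\bigr)
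\]
of $W$. Our first aim is to show that $\ell(W_0)\leqslant4c$ under the
hypothesis of Theorem~\ref{th:A}.

Choose a composition series of bimodules
\[
 W_0\supset W_1\supset\dots\supset W_n=0,\qquad B_j=W_{j-1}/W_j .
\]
Each $B_j$ is annihilated by $\rad E$, and by all factors of $A/J$ except one,
which we call $C_j$. So $B_j$ is a $D$-$C_j$-bimodule.

Consider the systems $Y=(V,U_j,\varphi_j)_{1\leqslant j\leqslant n}$, where $V$
is a right vector space over $D$, each $U_j$ is a right vector space over $C_j$,
and
\[
 \varphi_j:U_j\to V\otimes_DB_j
\]
is $C_j$-linear. By adjunction, $\varphi_j$ amounts to a $D$-linear map
$U_j\otimes_{C_j}\Hom_D(B_j,D)\to V$. These systems are therefore the modules
over the finite dimensional hereditary $\kappa$-algebra
\[
 H=\begin{pmatrix}\prod_jC_j&\bigoplus_j\Hom_D(B_j,D)\\0&D\end{pmatrix}.
\]

\begin{lemma}
\label{lem:3.1}
If $\ell(W_0)>4c$, then the quadratic form of $H$ is indefinite.
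\end{lemma}

\begin{proof}
Let $d$, $c_j$ and $b_j$ be the $\kappa$-dimensions of $D$, $C_j$ and $B_j$. The
quadratic form is
\[
 q(x_0,x_1,\dots,x_n)=dx_0^2+\sum_jc_jx_j^2-\sum_jb_jx_0x_j .
\]
We have $c_j\leqslant c$, $b_j\geqslant d$ and $\sum_jb_j=\ell(W_0)$. At $x_0=1$
and $x_j=b_j/2c_j$, the value of $q$ is
\[
 d-\sum_j\frac{b_j^2}{4c_j}\leqslant d\Bigl(1-\frac{\ell(W_0)}{4c}\Bigr)<0 .
 \qedhere
\]
\end{proof}

We now construct the functor $\Phi$. For $X\in\Mod A$, let
$X^\circ=\{x\in X\mid xI=0\}$. Let $\cC$ be the full subcategory of $\Mod A$
consisting of the $X$ with $X^\circ\in\Add Z$. It is closed under direct sums
and direct summands.

For $X\in\cC$, the right $E$-module $Q(X)=\Hom_A(Z,X^\circ)$ is projective.
Since $Z$ and $I$ are finitely generated, there are natural isomorphisms
\[
 Q(X)\otimes_EZ\cong X^\circ,\qquad Q(X)\otimes_EW\cong\Hom_A(I,X^\circ),
\]
which we treat as identifications. Multiplication defines a natural $A$-linear
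map
\[
 \mu_X:X\to\Hom_A(I,X^\circ),\qquad \mu_X(x)(a)=xa ,
\]
with kernel $X^\circ$. Since $Q(X)$ is projective, the $Q(X)\otimes_EW_j$ form a
chain of submodules of $Q(X)\otimes_EW$. Setting $V(X)=Q(X)\otimes_ED$, the
factors of this chain are the $V(X)\otimes_DB_j$. We let $U_j(X)$ be the image
of
\[
 \Im\mu_X\cap\bigl(Q(X)\otimes_EW_{j-1}\bigr)\longrightarrow V(X)\otimes_DB_j ,
\]
and we define $\Phi(X)$ to be the system formed by $V(X)$, the $U_j(X)$ and
their inclusions.

\begin{lemma}
\label{lem:3.2}
The functor $\Phi:\cC\to\Mod H$ is additive and commutes with direct sums. If
$X\in\cC$ has finite length, then $\Phi(X)$ is finite dimensional. If $X\in\cC$
is endofinite, then $\Phi(X)$ has finite length over $\End_AX$.
\end{lemma}

\begin{proof}
Every step of the construction is natural and commutes with direct sums. As a
module over $\End_AX$, each $U_j(X)$ is a subquotient of $X$. If $Z$ is
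generated by $m$ elements, then $V(X)$ is a subquotient of $X^m$. The last two
assertions follow.
\end{proof}

The next lemma is the heart of the proof. In general $D$ does not lift to a
subring of $E$, so we cannot expect to lift all endomorphisms of an $H$-module.
We lift only an action of $\Delta$, which suffices to control the endolength.

\begin{lemma}
\label{lem:3.3}
Let $Y=(V,U_j,\varphi_j)$ be a $\Delta$-$H$-bimodule of finite dimension over
$\Delta$, such that all the $\varphi_j$ are injective. Then there exists
$X\in\cC$, of endolength at most $\ell(Z)\dim_\Delta Y$, such that
$\Phi(X)\cong Y$ in $\Mod H$.
\end{lemma}

\begin{proof}
We regard $U_j$ as a subbimodule of $V\otimes_DB_j$. By Lemma~\ref{lem:2.5}(b),
we have $V\cong\Delta^r\otimes_\kappa D$ as a $\Delta$-$D$-bimodule, for some
$r\leqslant\dim_\Delta V$. Put $Q=\Omega^r\otimes_kE$. This is an
$\Omega$-$E$-bimodule which is free over $E$, and $Q\otimes_ED=V$.

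We view $\Omega$-$A$-bimodules as modules over $\Omega\otimes_kA^{\op}$. The
bimodule $Q\otimes_EW_0$ is annihilated by $J$, so it is semisimple by
Lemma~\ref{lem:2.5}(c). Hence we can choose subbimodules
$\widetilde U_j\subseteq Q\otimes_EW_{j-1}$ which map isomorphically onto the
$U_j\subseteq V\otimes_DB_j$. Their sum $U$ is direct. An element
$\sum_iu_i$, with $u_i\in\widetilde U_i$, lies in $Q\otimes_EW_{j-1}$ if and
only if $u_i=0$ for all $i<j$. Therefore
\begin{equation}
\tag{$*$}\label{eq:star}
 \text{the image of }U\cap(Q\otimes_EW_{j-1})\text{ in }V\otimes_DB_j
 \text{ is }U_j .
\end{equation}

Let $\pi:P\to U$ be a projective cover of bimodules. Its kernel is $PJ$, and $P$
is projective as a right $A$-module, by Lemma~\ref{lem:2.5}(c) and (a). By the
definition of $W_0$, restriction to $I$ is a surjection
\[
 \Hom_A(J,Q\otimes_EZ)=Q\otimes_E\Hom_A(J,Z)\longrightarrow Q\otimes_EW_0 .
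\]
So $\pi$ lifts to a bimodule morphism $g:P\to\Hom_A(J,Q\otimes_EZ)$. Its adjoint
is a bimodule morphism
\[
 f:PJ\cong P\otimes_AJ\longrightarrow Q\otimes_EZ,\qquad f(pa)=g(p)(a).
\]
Pushing out $0\to PJ\to P\to U\to0$ along $f$ gives an exact sequence of
$\Omega$-$A$-bimodules
\[
 0\to Q\otimes_EZ\to X\xrightarrow{\ \rho\ }U\to0 .
\]

The submodule $Q\otimes_EZ$ is annihilated by $I$. If $x\in X$ is the image of
$p\in P$, and $a\in I$, then $xa=f(pa)=g(p)(a)=\pi(p)(a)$. Consequently
\[
 xa=\rho(x)(a)\qquad\text{for all }x\in X,\ a\in I,
\]
where $U$ is viewed inside $\Hom_A(I,Q\otimes_EZ)$. It follows that
$X^\circ=\Ker\rho=Q\otimes_EZ$. Thus $X\in\cC$, $Q(X)=Q$ and $\Im\mu_X=U$. Now
\eqref{eq:star} shows that $\Phi(X)\cong Y$.

Finally, $\Omega$ acts on $X$ by $A$-endomorphisms. So the endolength of $X$ is
at most its length over $\Omega$, which is
$r\,\ell(Z)+\sum_j\dim_\Delta U_j\leqslant\ell(Z)\dim_\Delta Y$.
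\end{proof}

\begin{proposition}
\label{prop:3.4}
Assume that $\ell(W_0)>4c$. Then $A$ is not generically tame, and $A$ is
generically wild.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:3.1}, we may choose $F$ and $T$ as in Theorem~\ref{th:2.4}.
Write $R=F\langle x,y\rangle$. For $w\in F^\sharp$, let $\Delta_w$ be the
division subring of $F^\sharp$ generated by $F$, $u$ and $w$. We make $F^\sharp$
and $\Delta_w$ into right $R$-modules by means of the homomorphism $x\mapsto u$,
$y\mapsto w$.

An $R$-linear map between right $\Delta_w$-vector spaces is $\Delta_w$-linear,
since the scalars with which it commutes form a division subring. Put
$G_w=\Delta_w\otimes_RT$. It follows from Theorem~\ref{th:2.4} that
$N\mapsto N\otimes_{\Delta_w}G_w$ is a fully faithful functor from right
$\Delta_w$-vector spaces to $H$-modules. In particular, $G_w$ is indecomposable,
and it is infinite dimensional over $\kappa$.

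Let $Y_w=F^\sharp\otimes_RT$. This is a $\Delta$-$H$-bimodule, and
$\dim_\Delta Y_w\leqslant e$, where $e$ is the product of $[F:\kappa]$ and the
number of generators of $T$ over $R$. Note that $e$ does not depend on $w$. As
an $H$-module, $Y_w$ is a direct sum of copies of $G_w$. The kernel of a
structure map $\varphi_j$ always splits off as a semisimple direct summand, so
these maps are injective for $G_w$, and hence for $Y_w$. Lemma~\ref{lem:3.3}
provides $X\in\cC$ of endolength at most $e\,\ell(Z)$ with $\Phi(X)\cong Y_w$.

Decompose $X$ as in Theorem~\ref{th:2.3}(a). By Lemma~\ref{lem:3.2}, some
indecomposable summand $X_w$ satisfies $\Phi(X_w)\ne0$. As $\Phi(X_w)$ is a
direct summand of $Y_w=F^\sharp\otimes_{\Delta_w}G_w$, full faithfulness gives
\[
 \Phi(X_w)\cong N_w\otimes_{\Delta_w}G_w
\]
for a nonzero right $\Delta_w$-vector space $N_w$. This module is infinite
dimensional, so $X_w$ has infinite length. We have thus attached to each $w$ a
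generic $A$-module $X_w$ of endolength at most $e\,\ell(Z)$.

First take $w=u^i$ with $i\geqslant1$. The $R$-module $N_{u^i}$ is annihilated
by $y-x^j$ if and only if $j=i$. So these $R$-modules are pairwise
non-isomorphic. The same is then true of the $H$-modules
$\Phi(X_{u^i})\cong N_{u^i}\otimes_RT$, and therefore of the $X_{u^i}$. Hence
$A$ is not generically tame.

Next take $w=v$, and let $\Gamma=\End_AX_v$. By full faithfulness, the action of
$\Gamma$ on $\Phi(X_v)$ comes from a $\Gamma$-$\Delta_v$-bimodule structure on
$N_v$. As a $\Gamma$-module, $\Phi(X_v)$ is a nonzero direct sum of copies of
$N_v$. So $N_v$ has finite length over $\Gamma$, by Lemma~\ref{lem:3.2}. Then
$N_v/(\rad\Gamma)N_v$ is a nonzero finite dimensional vector space over
$\Gamma/\rad\Gamma$, on which $\Delta_v$ acts linearly from the right. This
embeds $\Delta_v$ in a matrix ring over $\Gamma/\rad\Gamma$. Since $\Delta_v$ is
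not a PI ring by Lemma~\ref{lem:2.5}(d), neither is $\Gamma$. Hence $A$ is
generically wild.
\end{proof}

The remaining two steps follow the outline of \cite{CCWX}. We give complete
proofs, as we need them for Artin algebras.

\begin{proposition}
\label{prop:3.5}
Assume that $A$ is generically tame, or is not generically wild. Then $\Fac J$
is of finite type.
\end{proposition}

\begin{proof}
We show by induction on $m$ that $\Fac(J/J^m)$ is of finite type. For
$m\leqslant2$ its modules are semisimple. Let $m\geqslant3$, and let
$Z_1,\dots,Z_t$ be the indecomposable modules in $\Fac(J/J^{m-1})$. The
hypothesis passes to $A/J^m$, so we may assume that $J^m=0$.

Let $Z\in\Fac J$ be indecomposable, and take $I=J^{m-1}$. By
Proposition~\ref{prop:3.4}, we have $\ell(W_0)\leqslant4c$. Since $Z$ is the sum
of the images of the morphisms $J\to Z$, its submodule $L=ZJ^{m-2}$ satisfies
\[
 L=\sum_{f:J\to Z}f(J^{m-1})=\sum_{w\in W_0}w(I).
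\]
The $k$-module $W_0$ is generated by at most $4c$ elements, so
$\ell(L)\leqslant4c\,\ell(A)$. Hence there is a number $s$, independent of $Z$,
such that $\ell(\Ext^1_A(Z_i,L))\leqslant s$ for all $i$.

The module $Z/L$ lies in $\Fac(J/J^{m-1})$, say $Z/L\cong\bigoplus_iZ_i^{m_i}$.
If $L=0$, then $Z$ is one of the $Z_i$. Suppose that $L\neq0$ and that $m_i>s$
for some $i$. The class of the extension $0\to L\to Z\to Z/L\to0$ has $m_i$
components in $\Ext_A^1(Z_i,L)$. One of them is a $k$-linear combination of the
others, and so it becomes zero after an automorphism of $Z_i^{m_i}$. Then $Z_i$
is a proper direct summand of $Z$, a contradiction.

Thus $m_i\leqslant s$ for all $i$, and the length of $Z$ is bounded. We conclude
by Lemma~\ref{lem:2.2}.
\end{proof}

The following lemma is a variant of Ringel's argument for torsionless-finite
algebras \cite[(4.1)]{R3}.

\begin{lemma}
\label{lem:3.6}
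Assume that $\Fac J=\add M'$ and $\Sub(A^*/\soc A^*)=\add M''$ for some
$M',M''\in\mod A$. Then $M=A\oplus A^*\oplus M'\oplus M''$ satisfies
$\gldim\End_AM\leqslant3$.
\end{lemma}

\begin{proof}
We apply Theorem~\ref{th:2.1}. It suffices to consider an indecomposable module
$X$ which is not injective. Let $tX$ be the largest submodule of $X$ lying in
$\Fac J$. It contains $XJ$, so $X/tX$ is semisimple.

Let $g:N\to X$ be a right $\add M''$-approximation, and let $\bar g$ be its
composite with $X\to X/tX$. Write $X/tX=\Im\bar g\oplus S$. Lift a projective
cover $P\to S$ to a morphism $P\to X$. We obtain an epimorphism
\[
 h:N\oplus P\oplus tX\longrightarrow X
\]
whose source lies in $\add M$.

Morphisms from $A$ to $X$ factor through $h$ because $h$ is surjective. Those
from $M'$ have image in $tX$, and those from $M''$ factor through $g$. A
morphism from an indecomposable injective module $E_0$ to $X$ cannot be a
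monomorphism. It therefore factors through $E_0/\soc E_0\in\add M''$, and hence
through $g$. So $h$ is a right $\add M$-approximation. Finally,
\[
 \Ker h\cong\Ker(N\oplus P\to X/tX)=\Ker\bar g\oplus PJ .
\]
Here $\Ker\bar g\in\add M''$, being a submodule of $N$, and $PJ\in\add M'$.
\end{proof}

We can now prove Theorem~\ref{th:A}, in a more precise form.

\begin{theorem}
\label{th:3.7}
Let $A$ be an Artin algebra which is generically tame, or which is not
generically wild. Then $\Fac J$ and $\Sub(A^*/\soc A^*)$ are of finite type. The
direct sum $M$ of their indecomposable modules, of $A$ and of $A^*$ satisfies
$\gldim\End_AM\leqslant3$. In particular, $\repdim A\leqslant3$.
\end{theorem}

\begin{proof}
By Theorem~\ref{th:2.3}, the hypothesis also holds for $A^{\op}$. We apply
Proposition~\ref{prop:3.5} to both algebras. The module $A^*/\soc A^*$ is the
dual of the left $A$-module $J$. So the duality carries the category of
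quotients of finite sums of this left module onto $\Sub(A^*/\soc A^*)$, which is
therefore of finite type. Now Lemma~\ref{lem:3.6} applies.
\end{proof}

\section{Algebras of representation dimension three}
\label{sec:varieties}

We begin with the homological consequences of Theorem~\ref{th:A}. They include
the first two assertions of Corollary~\ref{cor:C}.

\begin{corollary}
\label{cor:4.1}
Let $A$ be an Artin algebra which is generically tame, or which is not
generically wild.
\begin{enumerate}
\item[(a)] If $A$ is representation-infinite, then $\repdim A=3$.
\item[(b)] The finitistic dimensions of $A$ and $A^{\op}$ are finite.
\item[(c)] If $A$ is selfinjective, then its stable module category has
dimension at most one, in the sense of \cite{Ro}.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from Theorem~\ref{th:3.7} and \cite{Au}. Part (b) follows from
\cite{IT}, applied to $A$ and to $A^{\op}$. For (c), Theorem~\ref{th:2.1} shows
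that every object of the stable category is the cone of a morphism in $\add M$.
\end{proof}

For the rest of this section, $A$ is a finite dimensional algebra over an
algebraically closed field $K$, with $\repdim A\leqslant3$. We fix a
generator-cogenerator $M=M_1\oplus\dots\oplus M_s$ with
$\gldim\End_AM\leqslant3$, where the $M_i$ are indecomposable and pairwise
non-isomorphic. For $X\in\mod A$, we put
\[
 h(X)=\bigl(\dim_K\Hom_A(M_i,X)\bigr)_{1\leqslant i\leqslant s}.
\]
Let $\mod(A,d)$ be the variety of $A$-module structures on $K^d$. For
$h\in\mathbb N^s$, let $\mathcal Z_h$ be the set of $X\in\mod(A,d)$ with
$h(X)=h$. It is locally closed, by upper semicontinuity. All varieties carry
their reduced structure. Recall that an irreducible variety is \emph{stably
rational} if its product with some affine space is rational. The next statement
contains Theorem~\ref{th:B}.

\begin{theorem}
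\label{th:4.2}
Every nonempty $\mathcal Z_h$ is irreducible and stably rational. Each
irreducible component of $\mod(A,d)$ is the closure of some $\mathcal Z_h$. The
number of components is at most $\prod_{i=1}^s(1+d\dim_KM_i)$.
\end{theorem}

\begin{proof}
Assume that $\mathcal Z_h$ is nonempty, and put $N_0=\bigoplus_iM_i^{h_i}$.
Choosing bases of the spaces $\Hom_A(M_i,X)$, we see that every
$X\in\mathcal Z_h$ has a right $\add M$-approximation $N_0\to X$. The kernel
$N_1$ of any such approximation lies in $\add M$, by Theorem~\ref{th:2.1}, and
\[
 h(N_1)=h(N_0)-h .
\]
Since $\End_AM$ has finite global dimension, its Cartan matrix is invertible.
Hence a module in $\add M$ is determined by its vector $h(-)$. So the
isomorphism class of $N_1$ depends only on $h$.

Let $\mathcal E$ be the variety of triples $(X,p,i)$ such that
$X\in\mathcal Z_h$ and
\[
 0\to N_1\xrightarrow{\ i\ }N_0\xrightarrow{\ p\ }X\to0
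\]
is an exact sequence of $A$-modules. The projection $\mathcal E\to\mathcal Z_h$
is surjective. By the formula for $h(N_1)$, in every such sequence $p$ is a
right $\add M$-approximation. We describe $\mathcal E$ in two ways.

For a monomorphism $i:N_1\to N_0$, left exactness of $\Hom_A(M,-)$ gives
$h(\Coker i)\geqslant h$ in each coordinate. By upper semicontinuity, the
monomorphisms with $h(\Coker i)=h$ form an open subset $\mathcal U$ of the
vector space $\Hom_A(N_1,N_0)$. A point of $\mathcal E$ is the same as a point
$i\in\mathcal U$ together with a basis of $\Coker i$. Thus $\mathcal E$ is the
frame bundle of a vector bundle on $\mathcal U$. It is therefore irreducible and
rational. In particular, $\mathcal Z_h$ is irreducible.

On the other hand, the spaces $\Hom_A(N_0,X)$ and $\Hom_A(M,X)$ have constant
dimension on $\mathcal Z_h$, so they form vector bundles. The pairs $(X,p)$ in
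which $p$ is a right $\add M$-approximation form a nonempty open subset
$\mathcal B$ of the first bundle. On $\mathcal B$ we have $\Ker p\cong N_1$, so
the spaces $\Hom_A(N_1,\Ker p)$ also form a vector bundle. The variety
$\mathcal E$ is the open subset of this bundle consisting of the isomorphisms.
Hence $\mathcal E$ is birational to the product of $\mathcal Z_h$ with an affine
space, and $\mathcal Z_h$ is stably rational.

Finally, $0\leqslant h_i\leqslant d\dim_KM_i$. So $\mod(A,d)$ is the union of at
most $\prod_i(1+d\dim_KM_i)$ irreducible sets $\mathcal Z_h$, and each component
is the closure of one of them.
\end{proof}

Combining Theorems~\ref{th:3.7} and~\ref{th:4.2}, we obtain the last assertion
of Corollary~\ref{cor:C}. Here tame and generically tame are synonymous, by
\cite{CB2}.

\begin{corollary}
\label{cor:4.3}
Let $A$ be a tame algebra over an algebraically closed field. There exist
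finitely many modules $M_1,\dots,M_s$ such that, for all $d$, an irreducible
component of $\mod(A,d)$ is determined by the generic values on it of the
functions $\dim_K\Hom_A(M_i,-)$. In particular, the number of components is
$O(d^s)$.
\end{corollary}

\section{Examples}
\label{sec:examples}

Our first example explains why Theorem~\ref{th:3.7} is not obtained by extending
scalars.

\begin{example}
\label{ex:5.1}
Let $K=\mathbb F_2(a,b)$ be a field of rational functions, let
$L=K(\sqrt a,\sqrt b)$, and put
\[
 A=\begin{pmatrix}K&L\\0&L\end{pmatrix}.
\]
The centre of $A$ is $K$. Since $[L:K]=4$, the algebra $A$ is hereditary of
Euclidean type. It has a unique generic module \cite{R2}, so it is generically
tame.

Let $\overline K$ be an algebraic closure of $K$. Then
$L\otimes_K\overline K$ is isomorphic to $B=\overline K[x,y]/(x^2,y^2)$, and
$A\otimes_K\overline K$ is the one-point extension of $B$ by the module $B_B$.
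Its separated quiver properly contains the Kronecker quiver in a connected
component, so this algebra is wild. Moreover, its radical generates all
$B$-modules. Thus both the hypothesis and the conclusion of
Proposition~\ref{prop:3.5} are lost on passing to $\overline K$.
\end{example}

The second example illustrates the construction of Section~\ref{sec:radical}.

\begin{example}
\label{ex:5.2}
Let $A$ be the path algebra of the quiver $1\to2\rightrightarrows3$ over a field
$K$, and let $I=J^2$. The projective module at the vertex $2$ is a direct
summand of $J$. Hence $\Fac J$ contains the preprojective Kronecker module $Z$
of dimension vector $(0,m,m+1)$, for every $m\geqslant1$.

Here $c=1$, $E=K$ and $\dim_KW_0=m$. All the $B_j$ are one-dimensional, and $H$
is the path algebra of the $m$-subspace quiver. It is wild exactly when $m>4$,
so the constant in Lemma~\ref{lem:3.1} cannot be improved. Since $A$ is
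hereditary, we have $\repdim A=3$ by \cite{Au}. Therefore the finiteness
conditions of Lemma~\ref{lem:3.6} are not necessary for representation dimension
three.
\end{example}

Theorem~\ref{th:B} can also be used as a lower bound which requires no
computation of extension groups.

\begin{example}
\label{ex:5.3}
Let $K$ be algebraically closed, and let $f\in K[x,y,z]$ be a cubic form
defining a smooth plane curve $C$. Consider the quiver with vertices $0,1,2,3$
and three arrows $x,y,z$ from $i$ to $i+1$, for $i=0,1,2$. Let $A$ be its path
algebra modulo the commutativity relations and the relation $f$.

A module of dimension vector $(1,1,1,1)$ is given by three triples of scalars.
The modules for which all three triples are nonzero form an open subset of
$\mod(A,4)$. For such a module, the relations say that the triples are
proportional and define a point of $C$. Every point of $C$ arises in this way.
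Hence some irreducible component of $\mod(A,4)$ dominates a curve of genus one,
and so it is not stably rational. Theorem~\ref{th:4.2} gives
$\repdim A\geqslant4$.
\end{example}

\end{document}
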